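\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Man}{\mathrm{Man}}
\newcommand{\Operad}{\mathrm{Operad}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
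\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{On the Disc-presheaves of Milnor spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krannich, Kupers and Mezher proved that no finite stage of embedding calculus distinguishes a homotopy $(4i-1)$-sphere bounding a parallelisable manifold from the standard sphere, and asked about the limit. We show that the limit does not distinguish them either: the untruncated Disc-presheaves are equivalent. We apply this to factorization homology, to spaces of embeddings and to the automorphisms of the little discs operads.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth $d$-manifold. Its \emph{Disc-presheaf} $E_M$ assigns to a finite disjoint union $U$ of copies of $\R^d$ the space $\Emb(U,M)$. It records the framed configuration spaces of $M$ together with the natural maps between them, and it determines the factorization homology and the embedding calculus of $M$. Write $\bP_{d+1}$ for the group of homotopy $d$-spheres that bound parallelisable manifolds. In Theorem~\ref{th:main} we prove that, for $M$ connected and oriented,
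\begin{equation}\label{eq:main}
E_{M\#\Sigma}\simeq E_M\qquad\text{whenever } d=4i-1\geq 7 \text{ and } \Sigma\in\bP_{d+1}.
\end{equation}
In particular, all $28$ homotopy $7$-spheres have the same Disc-presheaf.

The closest earlier result is due to Krannich, Kupers and Mezher \cite[Theorem 2.1]{KKM}. For every finite $k$, they prove \eqref{eq:main} after restriction to unions of at most $k$ discs. They ask for which $\bP$-spheres it holds without truncation \cite[Question 1.2]{KKM}, and record that no two non-diffeomorphic closed manifolds of dimension at least $5$ were known to have equivalent presheaves. In dimension $4$ such pairs were found by Knudsen and Kupers, who asked whether $T_\infty\Emb(\Sigma,\Sigma')$ must be empty for non-diffeomorphic homotopy spheres \cite[Section 5]{KnK}. The equivalence \eqref{eq:main} answers the first question in all dimensions $4i-1\geq 7$, and shows that in each of them the answer to the second is no. We do not treat the Kervaire spheres, which have dimension $4i+1$.

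The difficulty is that equivalences of the truncations need not be compatible with each other. Relative to the complement of a disc, the $k$-truncated equivalences form a torsor over the group
\[
G_k=\pi_0T_k\Emb_\p(D^d,D^d).
\]
For $d=4i-1$ these groups are infinite, and a tower of torsors over infinite groups can have an empty limit. We prove that the tower $(G_k)$ satisfies the Mittag-Leffler condition (Theorem~\ref{th:ML}).

Our approach has a point in common with the work of Ducoulombier, Turchin and Willwacher \cite{DTW} on framed embedding spaces. They observe that labelling the points of a configuration by a space $X$, such as a space of frames, changes only the first stage of the tower. The labels can then be split off by a fiber sequence in which $X$ does not depend on the stage. We use sequences of this kind in two places. For the disc there is the fiber sequence
\begin{equation}\label{eq:deloop}
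T_k\Emb_\p(D^d,D^d)\longrightarrow\Omega^d\SO(d)\longrightarrow\Omega^d\Operad^h_{\leq k}(\lD_d,\lD_d),\qquad 1\leq k\leq\infty,
\end{equation}
first obtained by Boavida de Brito and Weiss \cite{BW2}, where $\lD_d$ is the little $d$-discs operad. Graph homology controls the right-hand term. What remains is to bound the index of the image of $G_k$ in $\pi_d\SO(d)$ \emph{independently of $k$}. For this we split off the framings of a closed hypersurface $W\subset D^d$. We show that the framed automorphisms of each truncation of $E_W$ form a residually finite group, whereas a fixed loop of framings of infinite order dies in every finite quotient of a framed mapping class group. The latter fact rests on a theorem of Deligne \cite{De}. Deligne's theorem was brought into this subject by Krannich and Randal-Williams \cite{KRW}, and residual finiteness of unframed truncated automorphisms is due to Mezher \cite{Mz}. The point of adding framings is that they turn the finite group $\bP_{d+1}$ used in \cite{KKM} into an infinite cyclic one.

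We give three applications.\vspace{7pt}

\noindent\textbf{Application 1: Simply connected manifolds.}
For closed simply connected manifolds $M$ and $N$ of dimension $d=4i-1\geq7$, one has $E_M\simeq E_N$ if and only if $N$ is diffeomorphic to $M\#\Sigma$ for some $\Sigma\in\bP_{d+1}$, see Corollary~\ref{c:class}.\vspace{7pt}

\noindent\textbf{Application 2: Factorization homology and embedding spaces.}
For $M$ and $\Sigma$ as in \eqref{eq:main} and any $\Disc_d$-algebra $R$, we obtain an equivalence
\[
\int_{M\#\Sigma}R\;\simeq\;\int_MR,
\]
natural in $R$. No finiteness or nilpotence condition is imposed on $R$. Likewise $\Emb(L,M\#\Sigma)\simeq\Emb(L,M)$ for every closed manifold $L$ of dimension at most $d-3$, see Corollary~\ref{c:fh}.\vspace{7pt}

\noindent\textbf{Application 3: The automorphisms of the little discs operad.}
For $d=4i-1\geq7$ the homomorphism
\[
\pi_d\SO(d)\longrightarrow\pi_d\Aut^h(\lD_d)
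\]
has finite image, see Corollary~\ref{c:aut}. Thus the rational Pontryagin class $p_i$, which extends to $B\mathrm{TOP}(d)$, does not extend to $B\Aut^h(\lD_d)$. For the rationalised operad $\lD_d^\Q$ this follows from \cite{FTW}, but that statement leaves open whether the image in the integral group has infinite order.\vspace{7pt}

A survey of Disc-presheaves is given in \cite{Ku}. A parallel result for topological quantum field theories is proved in \cite{GRW}.

\section{Presheaves on discs and the Taylor tower}\label{s:psh}

In this section we fix the language and describe how a path of self-embeddings of a hypersurface produces an embedding of the ambient disc. Manifolds are smooth, categories are $\infty$-categories, and limits and colimits of spaces are homotopy limits and colimits.

\subsection{Descent}
Let $\Man_d$ be the category of $d$-manifolds without boundary and their embeddings. For $1\leq k\leq\infty$, let $\Disc_{d,\leq k}$ be the full subcategory of finite disjoint unions of at most $k$ copies of $\R^d$. We denote by $E_M^{\leq k}$ the restriction of $\Emb(-,M)$ to it, and omit $k$ when $k=\infty$. Following \cite{BW1}, we set
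\[
T_k\Emb(M,N)=\Map(E_M^{\leq k},E_N^{\leq k}),\qquad\text{so that}\qquad T_\infty\Emb(M,N)\simeq\lim_{k<\infty}T_k\Emb(M,N).
\]

We also need the relative version. The objects of $\Man_d^\p$ are $d$-manifolds whose boundary is identified with $S^{d-1}$, and its morphisms are embeddings fixed on the boundary. The subcategory $\Disc^\p_{d,\leq k}$ consists of the disjoint unions of the collar $C=S^{d-1}\times[0,1)$ with at most $k$ discs. We define $E_A^{\leq k}$ and $T_k\Emb_\p(A,B)$ as before. In both settings, the value of $E_A$ on an object with $j$ discs is equivalent to the space $C_j^\fr(A)$ of ordered configurations of $j$ framed points in the interior of $A$.

\begin{lemma}\label{l:descent}
Let $(A_\alpha)$ be a poset of open subsets of $A$ containing $\p A$. Suppose that for each finite set $S$ of at most $k$ interior points, the $A_\alpha$ containing $S$ form a cofiltered poset. Then $\colim_\alpha E^{\leq k}_{A_\alpha}\to E_A^{\leq k}$ is an equivalence.
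\end{lemma}

\begin{proof}
For $j\leq k$ and each point of $C_j^\fr(A)$, the indices $\alpha$ for which $C_j^\fr(A_\alpha)$ contains that point form a weakly contractible poset. The Seifert--van Kampen theorem of \cite[Theorem A.3.1]{L} gives $\colim C_j^\fr(A_\alpha)\simeq C_j^\fr(A)$.
\end{proof}

The lemma applies to the poset $\cO_k(A)$ of open subsets that are objects of $\Disc_{d,\leq k}$, or of $\Disc^\p_{d,\leq k}$ in the relative case. Indeed, two such subsets containing $S$ both contain a union of small discs around $S$ and a thin collar. By the Yoneda lemma we recover the definition of \cite{W}:
\begin{equation}\label{eq:weiss}
T_k\Emb(A,B)\simeq\lim_{U\in\cO_k(A)}\Emb(U,B),
\end{equation}
and similarly for $T_k\Emb_\p$. The first stage is the space $\Bun(TA,TB)$ of bundle maps that are fiberwise isomorphisms.

\begin{lemma}\label{l:glue}
Let $F$ be a functor from $\Man_d^\p$ to a cocomplete category, such that $\colim_{U\in\cO_\infty(A)}F(U)\to F(A)$ is an equivalence for all $A$. If $E_A\simeq E_B$, then $F(A)\simeq F(B)$.
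\end{lemma}

\begin{proof}
Restrict $F$ to $\Disc_d^\p$, and let $\overline F$ be its colimit-preserving extension to presheaves. Lemma~\ref{l:descent} gives $\overline F(E_A)\simeq\colim_UF(U)\simeq F(A)$, and likewise for $B$.
\end{proof}

\begin{lemma}\label{l:invertible}
Suppose that $A,B\in\Man_d^\p$ have interiors diffeomorphic to $\R^d$. Then every map $u\colon E_A^{\leq k}\to E_B^{\leq k}$ is an equivalence.
\end{lemma}

\begin{proof}
The space $\Map(E_C^{\leq k},E_B^{\leq k})\simeq\Emb_\p(C,B)$ is contractible, so $u$ commutes up to homotopy with the inclusions of the collar. Choose an open disc $\R^d$ in the interior of $C$. Then $u$ commutes with the maps from $C_j^\fr(\R^d)$ to $C_j^\fr(A)$ and to $C_j^\fr(B)$, and both of these are equivalences.
\end{proof}

Consequently $G_k=\pi_0T_k\Emb_\p(D^d,D^d)$ is a group under composition, and $\pi_0T_k\Emb_\p(D^d,B)$ is either empty or a $G_k$-torsor. One has $G_1\cong\pi_d\SO(d)$.

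\subsection{From paths to embeddings}\label{ss:paths}
Put $m=d-1$. Let $W$ be a closed connected hypersurface in the interior of $D^d$, and choose a decomposition
\[
D^d=D_-\cup(W\times[0,1])\cup D_+,\qquad \p D^d\subset D_-.
\]
For $\varphi\in\Diff(W)$, let $D_\varphi$ be obtained by cutting off $D_+$ and regluing it so that its boundary point $(w,1)$ is attached to $(\varphi(w),1)$.

For $U\subset W$ open, put $D[U]=D^d\setminus((W\setminus U)\times[0,1])$. Consider a smooth path $\gamma_t$ in $\Emb(U,W)$ from the inclusion to $\varphi|_U$, stationary near its ends. It defines an embedding $D[U]\to D_\varphi$, equal to $(w,t)\mapsto(\gamma_t(w),t)$ on $U\times[0,1]$ and to the identity elsewhere. This is natural in $U$.

The sets $D[U]$ with $U\in\cO_k(W)$ satisfy the hypothesis of Lemma~\ref{l:descent}, because $S\subset D[U]$ means that $U$ contains the projection of $S\cap(W\times[0,1])$. Hence $\lim_UT_k\Emb_\p(D[U],D_\varphi)\simeq T_k\Emb_\p(D^d,D_\varphi)$. Taking the limit over $U$ and using \eqref{eq:weiss}, we obtain maps
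\begin{equation}\label{eq:sigma}
\sigma_k\colon\{\text{paths from $\id$ to $\varphi$ in }T_k\Emb(W,W)\}\longrightarrow T_k\Emb_\p(D^d,D_\varphi),
\end{equation}
compatible with the tower. This construction is a relative form of the gluing in \cite[Theorem 2.2]{KKM}.

Now let $d=4i-1\geq7$, and let $x\in H^d(\SO(d);\Q)$ be the primitive class corresponding to $p_i$. Both $\pi_d\SO(d)$ and $\pi_d\SO(m)$ have rank one, and evaluation of $x$ is non-zero on both. In particular we get a homomorphism $p\colon G_1\to\Q$ with finite kernel. We also write $p$ for its composite with $G_k\to G_1$.

\begin{lemma}\label{l:derivative}
Suppose that $W$ has a framing $\ell$. Let $\gamma$ be a loop at the identity in $T_k\Emb(W,W)$, and let $z\colon W\times S^1\to\SO(m)$ be the matrix, with respect to $\ell$, of its image in $\Bun(TW,TW)$. Then
\[
p(\sigma_k(\gamma))=\pm\langle z^*x,[W\times S^1]\rangle.
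\]
\end{lemma}

\begin{proof}
We may take $k=1$. The derivative of $(w,t)\mapsto(\gamma_t(w),t)$ is block triangular, and we deform its off-diagonal block linearly to zero. This is natural in $U$. So if $\gamma$ is a loop of bundle maps $\hat\gamma_t$ covering $\gamma_t$, then $\sigma_1(\gamma)$ equals $\hat\gamma_t\oplus1$ on $W\times[0,1]$ and the identity elsewhere.

Up to homotopy, the framing $\ell\oplus1$ differs from the standard framing of $D^d$ by a map $a\colon W\to\SO(d)$, after reversing $\ell$ if necessary. In the standard framing, $\sigma_1(\gamma)$ is therefore
\[
(w,t)\longmapsto a(\gamma_t(w))\,(z(w,t)\oplus1)\,a(w)^{-1}.
\]
Since $x$ is primitive, its pullback is the sum of the pullbacks along the three factors. The outer two vanish, because $a^*x\in H^d(W;\Q)=0$.
\end{proof}

\section{Framed automorphisms}\label{s:framed}

We now compare the framed automorphisms of a truncated presheaf with framed diffeomorphisms. The \emph{finite residual} of a group is the intersection of its subgroups of finite index. Homomorphisms preserve finite residuals, and a group is residually finite if its finite residual is trivial.

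\subsection{Splitting off the framings}
Let $\Fr(U)$ be the space of framings of an $m$-manifold $U$. On a union of $j$ discs it is $\OO(m)^{\times j}$, so as a presheaf on discs it is the sequence $X^{\times\bullet}$ of \cite{DTW} for $X=\OO(m)$. As there, it is seen entirely by the first stage. Indeed, $\Fr(U)$ is a space of sections over $U$, and $\colim_{U\in\cO_k(W)}U\simeq W$ by the proof of Lemma~\ref{l:descent}. Hence
\[
\Map(E_W^{\leq k},\Fr)\simeq\lim_{U\in\cO_k(W)}\Fr(U)\simeq\Fr(W)\qquad\text{for all }k\geq1.
\]
A framing $\ell$ of $W$ thus makes $E_W^{\leq k}$ an object over $\Fr$. Let $\Aut_k^\fr(W)$ be its space of automorphisms over $\Fr$. There is a fiber sequence
\begin{equation}\label{eq:framedseq}
\Aut_k^\fr(W)\longrightarrow\Aut(E_W^{\leq k})\longrightarrow\Fr(W),
\end{equation}
whose second map pulls back $\ell$ along the underlying bundle map.

\begin{thm}\label{th:rf}
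If $W$ is a closed simply connected framed manifold of dimension $m\geq3$ and $k<\infty$, then $\pi_0\Aut^\fr_k(W)$ is residually finite.
\end{thm}

This is a framed counterpart of \cite[Theorem 3.16]{Mz}. It follows from the two lemmas below. Call a presheaf \emph{finite} if it is built from the empty presheaf by attaching finitely many cells $c\times\Delta^q$ along $c\times\p\Delta^q$, with $c$ representable. Finite presheaves are closed under finite colimits.

\begin{lemma}\label{l:finite}
If $U$ is the interior of a compact manifold and $k<\infty$, then $E_U^{\leq k}$ is finite.
\end{lemma}

\begin{proof}
We use the handle induction of \cite{W}. Choose a finite handle decomposition, and induct first on the top index $q$ and then on the number of $q$-handles. A union of at most $k$ discs is representable. Otherwise choose disjoint closed subsets $K_0,\dots,K_k$ of $U$ as follows. If $q\geq1$, take parallel copies of the cocore of a $q$-handle. If $q=0$, take $k+1$ components.

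For non-empty $T\subset\{0,\dots,k\}$, let $U_T$ be the complement of the $K_t$ with $t\in T$. If $q\geq1$, then in $U_T$ the chosen handle is replaced by $|T|-1$ handles of index $q-1$. If $q=0$, then $U_T$ has fewer components. So $E^{\leq k}_{U_T}$ is finite by induction. A set of at most $k$ points misses some $K_t$, so there is a smallest $U_T$ containing it. By Lemma~\ref{l:descent}, $E_U^{\leq k}$ is the finite colimit of the $E_{U_T}^{\leq k}$.
\end{proof}

The next lemma is a version for diagrams of Sullivan's Hasse principle \cite{S}.

\begin{lemma}\label{l:hasse}
Let $X$ be a finite presheaf on a small category. Suppose that its values are simply connected with finitely generated homotopy groups. Then $\pi_0\Aut(X)$ is residually finite.
\end{lemma}

\begin{proof}
Let $Z$ be simply connected with finitely generated homotopy groups. Define $Z_s$ as the product, over the primes $l\leq s$, of the $s$-th Postnikov section of the $s$-th stage of the Bousfield--Kan tower of $Z$ for $\Z/l$. This is a tower under $Z$, functorial in $Z$. Each $Z_s$ is simply connected with finite homotopy groups, and $\widehat Z=\lim_sZ_s$ satisfies $\pi_*\widehat Z=\pi_*Z\otimes\widehat\Z$ \cite[Chapters I and VI]{BK}. Applying this objectwise gives presheaves $X_s$ and $\widehat X$.

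For a finite presheaf $Y$, induction over the cells shows that $\Map(Y,X_s)$ has finitely many components and finite homotopy groups. Therefore $\pi_j\Map(Y,\widehat X)=\lim_s\pi_j\Map(Y,X_s)$ for all $j\geq0$. We prove two claims by induction over the cells of $Y$.
\begin{itemize}
\item[(a)] For $j\geq1$ and every basepoint, $\pi_j\Map(Y,X)$ is polycyclic and $\pi_j\Map(Y,\widehat X)$ is its profinite completion.
\item[(b)] The map $\pi_0\Map(Y,X)\to\pi_0\Map(Y,\widehat X)$ is injective.
\end{itemize}
Let $Y'$ be obtained from $Y$ by attaching $c\times\Delta^q$. The restriction $\Map(Y',X)\to\Map(Y,X)$ is a pullback of $X(c)\to\Map(\p\Delta^q,X(c))$. At any basepoint of $\Map(Y',X)$ and for $j\geq1$, we get an exact sequence
\[
\pi_{j+1}\Map(Y,X)\to\pi_{j+q}X(c)\to\pi_j\Map(Y',X)\to\pi_j\Map(Y,X)\to\pi_{j+q-1}X(c).
\]
Since $X(c)$ is simply connected, the last arrow is a homomorphism for $j=1$ as well. Its cokernel $P$ for $j=1$ is the set of components of $\Map(Y',X)$ lying over the given component of $\Map(Y,X)$.

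The same holds for each $X_s$, and so for $\widehat X$ with continuous homomorphisms. Profinite completion is exact on polycyclic groups, so the five lemma gives (a) for $Y'$. By (a) for $Y$, the cokernel for $\widehat X$ is the completion of the finitely generated abelian group $P$. As $P$ injects into its completion, (b) follows for $Y'$.

Finally, let $u$ lie in the finite residual of $\pi_0\Aut(X)$. It acts trivially by precomposition on each finite set $\pi_0\Map(X,X_s)$. Hence $u$ and $\id$ have the same image in $\pi_0\Map(X,\widehat X)$, and $u=\id$ by (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rf}]
Presheaves over $\Fr$ are the same as presheaves on the category $(\Disc_{m,\leq k})_{/\Fr}$ of framed discs. Under this identification $E_W^{\leq k}$ is still finite, by Lemma~\ref{l:finite}. Its value on $j$ framed discs is the fiber of $C_j^\fr(W)\to\OO(m)^{\times j}$, which is the ordinary configuration space of $j$ points in $W$. This space is simply connected and has the homotopy type of a finite complex. So Lemma~\ref{l:hasse} applies.
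\end{proof}

\subsection{The framed mapping class group}\label{ss:mcg}
Let $n\geq3$ be odd and $m=2n$. Let $W_3=\#^3(S^n\times S^n)$, and let $V$ be the complement of an open disc in $W_3$. Fix a framing $\ell$ of $V$, and let $F$ be the space of framings that agree with $\ell$ on $\p V$. Put $\Gamma=\pi_0\Diff_\p(V)$, and let $\Gamma^\fr$ be the fundamental group of the homotopy orbit space $F/\!\!/\Diff_\p(V)$ at $\ell$. These groups were studied in \cite{KuRW}. There is an exact sequence
\[
\pi_1F\xrightarrow{\ \delta\ }\Gamma^\fr\longrightarrow\Gamma\longrightarrow\pi_0F.
\]
Since $F\simeq\Map_*(W_3,\SO(m))$, we also have exact sequences
\begin{equation}\label{eq:F}
\pi_{j+m}\SO(m)\longrightarrow\pi_jF\longrightarrow\Hom(H_nV,\pi_{j+n}\SO(m)).
\end{equation}
We use the case $j=1$ to regard elements of $\pi_{m+1}\SO(m)$ as loops of framings.

\begin{thm}\label{th:deligne}
There is an element $z\in\pi_{m+1}\SO(m)$ of infinite order such that $\delta(z)$ lies in the finite residual of $\Gamma^\fr$.
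\end{thm}

Let $\mu\in H^2(\Sp_6(\Z);\Z)$ classify the preimage of $\Sp_6(\Z)$ in the universal cover of $\Sp_6(\R)$, a central extension by $\Z$. We use three published results.
\begin{itemize}
\item[$\blacktriangleright$] (Deligne \cite{De}.) Every subgroup of finite index in this extension contains $2\Z$.
\item[$\blacktriangleright$] (Meyer \cite{Me}.) The total space of an oriented $W_3$-bundle over a closed oriented surface $B$ has signature $\pm4\langle\mu,[B]\rangle$, where $\mu$ is pulled back along the action on $H_n$.
\item[$\blacktriangleright$] (Kreck \cite{Kr}, see also \cite{KuRW}.) The image of $\Gamma\to\Sp_6(\Z)$ has finite index. The kernel $I$ has a surjection $\chi\colon I\to\Hom(H_nV,S\pi_n\SO(n))$ with finite kernel. Here $S\pi_n\SO(n)$ is the image of $\pi_n\SO(n)$ in $\pi_n\SO(n+1)$, and $\chi$ records the derivative along embedded $n$-spheres.
\end{itemize}

\begin{lemma}\label{l:structure}
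The image $G$ of $\Gamma^\fr$ in $\Sp_6(\Z)$ has finite index. If $z_0\in\pi_{m+1}\SO(m)$ has infinite order, then $\delta(z_0)$ generates a subgroup of finite index in the kernel $K$ of $\Gamma^\fr\to G$.
\end{lemma}

\begin{proof}
The group $\pi_m\SO(m)$ is finite, so by \eqref{eq:F} the map $\pi_0F\to\Hom(H_nV,\pi_n\SO(m))$ is finite-to-one. The group $I$ acts on its target by translations, through $\chi$ and the stabilisation $S\pi_n\SO(n)\to\pi_n\SO(m)$. For odd $n$ this stabilisation has finite kernel and cokernel. Hence $I$ acts on $\pi_0F$ with finitely many orbits and finite stabilisers.

The stabiliser in $\Gamma$ of the orbit $I\ell$ therefore has finite index, and its image in $\Sp_6(\Z)$ is $G$. The quotient $K/\delta(\pi_1F)$ is the stabiliser of $\ell$ in $I$, so it is finite. Lastly, $\pi_{n+1}\SO(m)$ is finite and $\pi_{m+1}\SO(m)$ has rank one. By \eqref{eq:F}, $z_0$ generates a subgroup of finite index in $\pi_1F$.
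\end{proof}

\begin{lemma}\label{l:signature}
The pullback of $\mu$ to $H^2(\Gamma^\fr;\Z)$ has finite order.
\end{lemma}

\begin{proof}
The group $\Gamma^\fr$ is finitely generated by Lemma~\ref{l:structure}, so it suffices to show that $\mu$ vanishes on $H_2(\Gamma^\fr;\Z)$. Every class in this group is represented by a map from a closed oriented surface $B$ to $F/\!\!/\Diff_\p(V)$. Such a map gives a $V$-bundle with trivialised boundary and a vertical framing that is constant on the boundary.

Glue in $B\times D^m$ to get a $W_3$-bundle $Y\to B$. Its vertical tangent bundle is pulled back along the collapse $Y\to(B\times D^m)/(B\times\p D^m)\to S^m$. The surface is stably parallelisable and $m\equiv2\pmod4$, so all rational Pontryagin classes of $Y$ vanish. Thus $Y$ has signature zero, and Meyer's formula gives $\langle\mu,[B]\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:deligne}]
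Choose $r\geq1$ with $r\mu=0$ on $\Gamma^\fr$, and let $\widetilde G_r$ be the central extension of $G$ by $\Z$ with class $r\mu$. It contains $\widetilde G_1$ with index $r$, by an inclusion that is multiplication by $r$ on $\Z$. By Deligne's theorem, every subgroup of finite index in $\widetilde G_r$ contains $2r\Z$. In particular this extension does not split.

By the choice of $r$, the map $\Gamma^\fr\to G$ lifts to $\rho\colon\Gamma^\fr\to\widetilde G_r$. The subgroup $\rho(K)\subset\Z$ is non-zero, since otherwise $\rho$ would induce a splitting. Hence the image of $\rho$ has finite index. As $K$ is virtually cyclic, the kernel $T\subset K$ of $\rho$ is finite.

Put $y=\delta(2rz_0)$, so that $\rho(y)\in2r\Z$. Let $\Delta\subset\Gamma^\fr$ be a normal subgroup of finite index. Then $\rho(\Delta)$ has finite index in $\widetilde G_r$ and so contains $\rho(y)$. Thus $y\in\Delta T$, and $y^{|T|}\in\Delta$. The element $z=2r|T|z_0$ has the required property.
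\end{proof}

\section{The tower of the disc}\label{s:tower}

Recall that $G_k=\pi_0T_k\Emb_\p(D^d,D^d)$. Let $H_k$ be the image and $N_k$ the kernel of $G_k\to G_1=\pi_d\SO(d)$. This section proves the following statement.

\begin{thm}\label{th:ML}
For $d\geq6$ the tower $(G_k)_{k<\infty}$ satisfies the Mittag-Leffler condition: for each $k$, the image of $G_j\to G_k$ is independent of $j$ for large $j$. Moreover, the image of $G_\infty$ in $\pi_d\SO(d)$ has finite index.
\end{thm}

\begin{proof}
By Proposition~\ref{p:index} below, the decreasing subgroups $H_j$ are eventually equal to a subgroup $H$ of finite index. Fix $k$, and let $I_j\subset G_k$ be the image of $G_j$. For large $j$ the group $I_j$ maps onto $H$, and the kernel is the image of $N_j$ in $N_k$. These kernels decrease, and they are eventually finite by Proposition~\ref{p:kernel}. So they stabilise, and then so do the $I_j$.

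The Mittag-Leffler condition implies that $\lim_kG_k$ maps onto $H$. Since $G_\infty\to\lim_kG_k$ is surjective, the last claim follows.
\end{proof}

\subsection{The image in the first stage}

\begin{prop}\label{p:index}
For $d\geq6$, the index of $H_k$ in $\pi_d\SO(d)$ is finite and bounded independently of $k<\infty$.
\end{prop}

\begin{proof}
The group $\pi_d\SO(d)$ is finite unless $d\equiv3\pmod4$. So assume $d=2n+1$ with $n\geq3$ odd, put $m=2n$, and consider
\[
W=W_3\#(S^2\times S^{m-2})\#(S^2\times S^{m-2}).
\]
This manifold is simply connected and embeds as a hypersurface in $D^d$. Its Euler characteristic is zero, so its Gauss map is null-homotopic and it has a framing $\ell$. Restrict $\ell$ to $V\subset W$, and let $z$ be the element of Theorem~\ref{th:deligne}. It does not depend on $k$, and $N=\langle x,z\rangle$ is non-zero.

Extend diffeomorphisms of $V$ by the identity and framings by $\ell$. Passing to presheaves gives a map from the fiber sequence defining $\Gamma^\fr$ to \eqref{eq:framedseq}, and hence a commutative square
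\[
\begin{array}{ccc}
\pi_1F&\xrightarrow{\ \delta\ }&\Gamma^\fr\\
\downarrow&&\downarrow\\
\pi_1\Fr(W)&\longrightarrow&\pi_0\Aut_k^\fr(W).
\end{array}
\]
By Theorems~\ref{th:rf} and~\ref{th:deligne}, the element $\delta(z)$ dies in $\pi_0\Aut^\fr_k(W)$. By exactness in \eqref{eq:framedseq}, the image of $z$ in $\pi_1\Fr(W)$ comes from a loop $\gamma_k$ in $\Aut(E_W^{\leq k})$.

Up to homotopy, the matrix of $\gamma_k$ with respect to $\ell$ is the composite of a degree one map $W\times S^1\to S^{m+1}$ with $z$. Lemma~\ref{l:derivative} gives $p(\sigma_k(\gamma_k))=\pm N$. Therefore
\[
[G_1:H_k]\leq|\ker(p\colon G_1\to\Q)|\cdot[p(G_1):N\Z],
\]
and the right-hand side is finite and independent of $k$.
\end{proof}

\subsection{The kernel of the map to the first stage}
We use the fiber sequence \eqref{eq:deloop}. It is natural in $k$, and its first map is the projection to the first stage, see \cite[Section 1]{BW2}. It also results from combining \cite{DT} with the main theorem of \cite{DTW} for $X=\SO(d)$.

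We further need the computation of Fresse, Turchin and Willwacher \cite[Corollary 5]{FTW}. For $j\geq1$, with the rationalisation map as basepoint,
\[
\pi_j\Operad^h(\lD_d,\lD_d^\Q)\cong H_j(\GC_d^2).
\]
As explained after that corollary, the one-loop part of this graph homology lies in degrees at most $d-1$, and the part of loop order $g\geq2$ lies in degrees at least $g(d-3)+2$. Hence
\begin{equation}\label{eq:gap}
\pi_{d+1}\Operad^h(\lD_d,\lD_d^\Q)=0\qquad\text{for }d\geq6.
\end{equation}

\begin{prop}\label{p:kernel}
For $d\geq6$ and each finite $k$, the image of $N_j\to N_k$ is finite for large $j$.
\end{prop}

\begin{proof}
Put $A_k=\pi_{d+1}\Operad^h_{\leq k}(\lD_d,\lD_d)$, based at the identity. By \eqref{eq:deloop} there are surjections $A_k\to N_k$ compatible with the towers. So it suffices to prove the claim for $(A_k)$.

The group $A_k$ is finitely generated, and
\[
A_k\otimes\Q\cong\pi_{d+1}\Operad^h_{\leq k}(\lD_d,\lD_d^\Q),
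\]
see \cite[Section 10]{FTW} and \cite[Section 7]{KK}. We recall the reason. Take the Fulton--MacPherson operad as a cofibrant source. Its $k$-th component is a compact manifold with corners and a free action of the symmetric group. So the $k$-truncated mapping space to a reduced operad $\mathcal Q$ is built from the spaces $\mathcal Q(j)$, $j\leq k$, by finitely many pullbacks, naturally in $\mathcal Q$. The spaces $\lD_d(j)$ are simply connected of finite type, and both assertions follow from the Mayer--Vietoris sequences in degrees at least $2$.

The group in \eqref{eq:gap} surjects onto $\lim_k(A_k\otimes\Q)$, so this limit is zero. In a tower of finite-dimensional vector spaces the images stabilise, and the limit surjects onto the stable images. Hence $A_j\otimes\Q\to A_k\otimes\Q$ is zero for large $j$. The image of $A_j$ in $A_k$ is then finitely generated and torsion, so it is finite.
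\end{proof}

\section{The Milnor spheres}\label{s:last}

\begin{thm}\label{th:main}
Let $d=4i-1\geq7$ and $\Sigma\in\bP_{d+1}$. Then $E_{D^d\#\Sigma}\simeq E_{D^d}$ as presheaves on $\Disc_d^\p$. For every connected oriented $d$-manifold $M$, one has $E_{M\#\Sigma}\simeq E_M$ as presheaves on $\Disc_d$.
\end{thm}

\begin{proof}
Embed $W_3$ as a hypersurface in $D^d$. There is a diffeomorphism $\varphi$ of $W_3$, supported in a disc, such that $D_\varphi\cong D^d\#\Sigma$ relative to the boundary. By \cite[Theorem 2.3]{KKM}, its class lies in the finite residual of $\pi_0\Diff^+(W_3)$. By \cite[Theorem 3.16]{Mz}, the oriented automorphisms of $E_{W_3}^{\leq k}$ form a residually finite group for $k<\infty$. So $\varphi$ is connected to the identity in $T_k\Emb(W_3,W_3)$ for every finite $k$, as observed in the proof of \cite[Theorem 2.1]{KKM}. Applying \eqref{eq:sigma}, we see that all the sets
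\[
S_k=\pi_0T_k\Emb_\p(D^d,D_\varphi),\qquad k<\infty,
\]
are non-empty.

By Lemma~\ref{l:invertible}, $S_k$ is a $G_k$-torsor. The image of $S_j$ in $S_k$ is one orbit of the image of $G_j$ in $G_k$. These orbits are nested, and they stabilise by Theorem~\ref{th:ML}. The stable images form a tower of non-empty sets and surjections, so $\lim_kS_k$ is non-empty. Therefore $T_\infty\Emb_\p(D^d,D_\varphi)$ is non-empty. Any point of it is an equivalence $E_{D^d}\to E_{D_\varphi}$, again by Lemma~\ref{l:invertible}.

For the second claim, let $M^\circ$ be the complement of an open disc in $M$. The functor $A\mapsto E_{M^\circ\cup A}$ satisfies the hypothesis of Lemma~\ref{l:glue}, by Lemma~\ref{l:descent} applied to the open sets $M^\circ\cup U$. Its values on $D^d$ and $D_\varphi$ are $E_M$ and $E_{M\#\Sigma}$.
\end{proof}

\begin{cor}\label{c:class}
For closed simply connected manifolds $M$ and $N$ of dimension $d=4i-1\geq7$, the following are equivalent:
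\begin{itemize}
\item[(i)] $E_M\simeq E_N$;
\item[(ii)] $E_M^{\leq2}\simeq E_N^{\leq2}$;
\item[(iii)] $N$ is diffeomorphic to $M\#\Sigma$ for some $\Sigma\in\bP_{d+1}$.
\end{itemize}
\end{cor}

\begin{proof}
The implication (iii)$\Rightarrow$(i) is Theorem~\ref{th:main}, and (i)$\Rightarrow$(ii) is restriction. The remaining implication combines known results. By \cite[Theorem 2.6]{KKM}, an equivalence as in (ii) gives a homotopy equivalence $N\to M$, covered by an isomorphism of tangent bundles, that preserves the stable collapse maps. It is therefore normally cobordant to the identity of $M$. The Browder--Novikov theorem \cite[Section II.3]{Br} gives (iii).
\end{proof}

\begin{cor}\label{c:fh}
Let $M$ and $\Sigma$ be as in Theorem~\ref{th:main}.
\begin{itemize}
\item[(i)] For $\Disc_d$-algebras $R$ in any presentably symmetric monoidal category, $\int_{M\#\Sigma}R\simeq\int_MR$ naturally in $R$.
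\item[(ii)] For every closed manifold $L$ of dimension $l\leq d-3$, one has $\Emb(L,M\#\Sigma)\simeq\Emb(L,M)$.
\end{itemize}
\end{cor}

\begin{proof}
Factorization homology is the coend of $E_M$ and $R$ over $\Disc_d$ \cite{AF}, which gives (i). For (ii), consider the functor sending $A$ to the presheaf $\Emb(-,M^\circ\cup A)$ on $\Disc_l$. Its values are equivalent to bundles over the configuration spaces of $M^\circ\cup A$, so the proof of Lemma~\ref{l:descent} verifies the hypothesis of Lemma~\ref{l:glue}. Taking maps from $E_L$ gives $T_\infty\Emb(L,M\#\Sigma)\simeq T_\infty\Emb(L,M)$. Both towers converge in codimension at least three \cite{GW,GK}.
\end{proof}

\begin{cor}\label{c:aut}
For $d=4i-1\geq7$, the homomorphism $\pi_d\SO(d)\to\pi_d\Aut^h(\lD_d)$ has finite image. The class $p_i\in H^{4i}(B\SO(d);\Q)$ is not pulled back from $B\Aut^h(\lD_d)$.
\end{cor}

\begin{proof}
By \eqref{eq:deloop} for $k=\infty$, the kernel is the image of $G_\infty$. It has finite index by Theorem~\ref{th:ML}. So there is a map $S^{4i}\to B\SO(d)$ on which $p_i$ is non-zero and which becomes null-homotopic in $B\Aut^h(\lD_d)$.
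\end{proof}

\begin{rem}
As in Section~\ref{s:framed}, a tangential structure on $M$ is a map from $E_M$ to a fixed presheaf. Theorem~\ref{th:main} therefore matches the tangential structures on $M\#\Sigma$ with those on $M$. For example, for every framing of an exotic $7$-sphere there is a framing of $S^7$ such that the two framed manifolds have the same factorization homology with coefficients in all $\lD_7$-algebras.
\end{rem}

\end{document}
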